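# Subquadratic solvers for Euclidean distance matrices in high dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

Linear systems in a matrix of pairwise distances underlie radial basis function interpolation, kriging, and the construction of balancing weights. These matrices are dense, have full rank, and can be arbitrarily ill-conditioned. Existing fast methods require a small dimension, regularization, or assumptions on the spectrum. In this paper we remove all three requirements. For any $n$ points in $\mathbb R^d$ whose distances lie in $[1,\Phi]$, we construct $(1\pm\varepsilon)$ spectral approximations of the Euclidean distance matrix and of its inverse on the space of zero-sum vectors. Both can be built and applied in time $n^{1.626}\,\mathrm{poly}(d,\log(n\Phi),1/\varepsilon)$. Thus the unregularized interpolation problem can be solved to relative error $\varepsilon$ in the energy norm in less time than it takes to write down its matrix. The same holds for every power of the distance below two and for Matérn covariances of smoothness below one, including the exponential covariance.

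## 1 Introduction

The matrix of Euclidean distances between $n$ points is one of the basic dense matrices of statistics and numerical analysis. On vectors that sum to zero its negative is positive definite (Schoenberg, 1938), and the resulting quadratic form is the energy distance (Székely and Rizzo, 2013). Solving a linear system in this matrix gives the interpolant for the linear radial basis function, or equivalently the kriging predictor for a linear variogram. A general solver needs the time of a matrix multiplication, whose exponent has recently been bounded by $9/4$ (OpenAI, 2026).

In small dimension much better methods exist. Faul et al. (2005) introduced a preconditioned Krylov iteration that converges quickly in experiments, and Gumerov and Duraiswami (2007) and Geoga and O'Neil (2026) combine such iterations with the fast multipole method. Schäfer et al. (2021) prove nearly linear running times for Green's functions of elliptic operators on homogeneously distributed points. The cost of these fast algorithms grows exponentially with the dimension.

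In high dimension the available guarantees are of a different kind. Random features and Nyström methods approximate a regularized kernel matrix spectrally, at a cost of at least $n$ times its statistical dimension (Musco and Musco, 2017; Ahle et al., 2020; Woodruff and Zandieh, 2020). Without regularization this is at least $n^2$. Methods based on density estimation give subquadratic matrix-vector products for nonnegative vectors (Backurs et al., 2021; Shah et al., 2025) or under a sparsity assumption (Indyk et al., 2025). Solvers that exploit an assumed polynomial decay of the spectrum take at least quadratic time (Dereziński et al., 2024). Indyk and Silwal (2022) ask which basic tasks of linear algebra can be accelerated for distance matrices. For the Euclidean distance, their approximations have errors that are small relative to the whole matrix. Such errors can overwhelm the small eigenvalues, which govern the solution of a linear system. To our knowledge, it has remained open whether Euclidean distance systems on arbitrary points can be solved in subquadratic time, even to constant accuracy, once the dimension is much larger than $\log n$.

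We answer this question affirmatively, in three steps. First, we bound the correlation of an arbitrary signed vector with a smooth function in terms of a Gaussian kernel of smaller bandwidth. A distance matrix contains Gaussian kernels of all small bandwidths, so this bound lets the matrix act as its own regularizer. Second, we approximate the matrix by a short sum of Hadamard products of matrices of rank about $\sqrt n$. Such a product can have full rank, yet it can be applied to a vector in subquadratic time. Finally, we show that a weighted single-linkage tree approximates the inverse once a small random set of points has been eliminated. This leads to a recursive solver.

Several of our tools have precedents. We use an inequality of Vybíral (2020), the Fourier features of Rahimi and Recht (2007), and a version of the localization formula for Schrödinger operators (Simon, 1983). Applying rectangular matrix multiplication to the two halves of a tensor product goes back to Valiant (2015). Tensor products are compressed one factor at a time by Ahle et al. (2020) and Woodruff and Zandieh (2020). Our tree bound is a multiscale relative of the eigenvalue bound of Ball (1992). The solver combines the balancing preconditioner of Mandel (1993) with the recursive Chebyshev scheme of Spielman and Teng (2014).

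Section 2 fixes notation and reduces the distance matrix to Gaussian matrices. Section 3 presents the constructions and the main results, Theorems 3.4 and 3.7. Section 4 gives an application to balancing weights, and Section 5 discusses limitations. Standard tools and all proofs follow the discussion.

## 2 Distance Matrices, Interpolation, and Scale

### 2.1 Setup, notation, and assumptions

Fix $\alpha\in(0,2)$. For $\kappa\ge0$ let
$$w(t)=t^{-1-\alpha/2}e^{-\kappa/t},\qquad \gamma(r)=\int_0^\infty(1-e^{-tr^2})\,w(t)\,dt .$$
When $\kappa=0$, $\gamma(r)$ is a multiple of $r^\alpha$. When $\kappa>0$, it is the variogram of a Matérn covariance of smoothness $\alpha/2$. For example, $\alpha=1$ gives a multiple of $1-e^{-2\sqrt\kappa\, r}$.

The input is a set $X\subset\mathbb R^d$ of $n\ge2$ points, scaled so that $\kappa\le1$ and all pairwise distances lie in a given interval $[1,\Phi]$. We make no other assumption on $X$.

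For a symmetric matrix $M$ write $M[a]=a^{\mathsf T}Ma$, and write $M\preceq M'$ if $M[a]\le M'[a]$ for all $a$ in the space under consideration. Entrywise products of matrices are denoted by $\circ$, and products of functions with vectors are also entrywise. Let $K_t(x,y)=e^{-t|x-y|^2}$, and let $V=\{a\in\mathbb R^X:\sum_xa_x=0\}$. Our object is the positive definite operator $G$ on $V$ defined by
$$G[a]=-\sum_{x,y\in X}a_xa_y\,\gamma(|x-y|)=\int_0^\infty K_t[a]\,w(t)\,dt .\tag{1}$$
Given data $f$, centered so that $f\in V$, the vector $a=G^{-1}f$ is the coefficient vector of the interpolant $c-\sum_ya_y\gamma(|\cdot-y|)$. This is ordinary kriging with no nugget. For $Y\subseteq X$, let $V_Y\subseteq V$ consist of the vectors supported on $Y$, and let $G_Y$ be the restriction of the form (1) to $V_Y$.

We count operations in exact real arithmetic. Rounding, elementary functions, $\gamma$, the normal distribution function, and uniform and normal random draws have unit cost. Fix $\theta\in(3/2,2]$ such that a matrix product with dimensions $\lceil\sqrt N\rceil$, $N$, $\lceil\sqrt N\rceil$, in any order, takes $O(N^\theta)$ operations. Le Gall and Urrutia (2018) show that a product with dimensions $m,m^2,m$ takes $O(m^{3.2517})$ operations, so we may take
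$$\theta=1.626 .$$
The constants $C$ and the polynomials "poly" depend only on $\alpha$ and $\theta$, and may change from line to line.

### 2.2 Two inequalities for Gaussian matrices

The first inequality is due to Vybíral (2020).

**Lemma 2.1.** *If $a$ is supported on at most $m$ points, then $(\sum_xa_x)^2\le m\,K_t[a]$ for every $t>0$.*

Truncating a vector sharply can greatly increase its Gaussian energy. The second inequality shows that a smoothed truncation is harmless, provided the bandwidth is reduced slightly. Let $p_v$ denote the $N(0,vI_d)$ density.

**Lemma 2.2.** *Let $\varphi$ be a measurable map from $\mathbb R^d$ to a separable real Hilbert space, with $\|\varphi\|\le1$. For $h,t>0$ put $\psi=\varphi*p_{h^2}$, $t'=t+1/(4h^2)$, and $K_t^\psi(x,y)=\langle\psi(x),\psi(y)\rangle K_t(x,y)$. Then*
$$K_t^\psi\preceq(t'/t)^{d/2}K_{t'} .\tag{2}$$
*Suppose further that $\|\varphi\|\equiv1$ and that $\mathbb E\|\varphi(z+\xi)-\varphi(z)\|^2\le\delta^2$ for all $z$, where $\xi\sim N(0,(h^2+1/(4t))I_d)$. Then*
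$$\big|K_t^\psi[a]^{1/2}-K_t[a]^{1/2}\big|\le\delta\,(t'/t)^{d/4}K_{t'}[a]^{1/2}.\tag{3}$$

The factor $(t'/t)^{d/2}$ is less than 2 whenever $h^2t\ge d$. Taking $\varphi\equiv1$ in (2) shows that $t^{d/2}K_t[a]$ is nondecreasing in $t$.

### 2.3 A decomposition into Gaussian scales

This monotonicity allows us to discretize (1) with a relative error.

**Lemma 2.3.** *We have $G[a]\ge\|a\|^2/(C\log n)$ on $V$. Given $\varepsilon\in(0,1)$, let $\eta=\varepsilon/(8d+16)$, $t_j=e^{j\eta}$ and $w_j=\eta\,t_jw(t_j)$. For a suitable $B=(n\Phi/\varepsilon)^C$, the sums over those $j\in\mathbb Z$ with $1/B\le t_j\le B$ satisfy $\sum_jw_j\le CB$ and, on $V$,*
$$(1-\varepsilon)G\preceq\sum_jw_jK_{t_j}\preceq(1+\varepsilon)G,\qquad\sum_jw_jK_{\rho t_j}\preceq2\rho\,G\quad(\rho\ge1).$$

It is therefore enough to approximate each $K_t$ with an error that is small relative to $K_{\rho t}$, for a few moderately large values of $\rho$.

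## 3 Approximating and Inverting Distance Matrices with Hadamard Products and Trees

### 3.1 A substitute for regularization

Let $\Lambda\ge\log(2n)$ be a parameter, and put
$$\lambda=ne^{-\Lambda},\qquad\Omega=\sqrt{6(d+\Lambda)},\qquad h_0=\frac1{16d^2\Omega^2},\qquad T=\frac{d+1/4}{h_0^2}.$$
We will take $\Lambda$ logarithmic in the problem parameters and large enough that $\lambda$ is negligible. Note that $T=\mathrm{poly}(d,\Lambda)$. For an entire function $F$ on $\mathbb C^d$, let $\mathcal M_y(F)$ be the average of $|F|^2$ over the ball in $\mathbb C^d$ with center $y$ and radius $1/\Omega$.

**Lemma 3.1.** *Let $F$ be entire, real on $\mathbb R^d$, and such that $|F(z)|\le\exp(\Omega|\mathrm{Im}\,z|+2|\mathrm{Im}\,z|^2)$. For every set $Y\subset\mathbb R^d$ of at most $n$ points and every $a\in\mathbb R^Y$,*
$$\Big(\sum_{y\in Y}a_yF(y)\Big)^2\le C\Big(1+\sum_{y\in Y}\mathcal M_y(F)\Big)\big(K_T[a]+\lambda\|a\|^2\big).$$

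The Cauchy–Schwarz inequality gives a similar bound with $\|a\|^2$ as the last factor, and that is the bound used for regularized problems. Lemma 3.1 replaces $\|a\|^2$ by $K_T[a]$, which can be far smaller when the points are clustered. By Lemma 2.3, this smaller quantity is controlled by $G$.

### 3.2 A new construction: sums of Hadamard products

Let $Y$ consist of $N\le n$ points in the ball of radius $r$ about the origin. Given $\varepsilon\in(0,1)$, set
$$J=\lceil4r^2+\Lambda\rceil,\qquad q=\lceil J^2/\varepsilon\rceil,\qquad\tau=1/q,\qquad k=\lceil C\Lambda\sqrt N/\varepsilon^2\rceil,$$
and define the entire map $\chi(z)=\exp(-\tau\sum_iz_i^2)\,(1,\sqrt{2\tau}\,z)\in\mathbb C^{d+1}$. Starting from $v_0\equiv1$, perform the following for $s=1,\dots,q$, with fresh randomness each time.

1. Put $u_s=v_{s-1}\otimes\chi$.
2. Draw $k$ independent points of $\mathbb C^d$, each uniform in the ball of radius $1/\Omega$ about a uniformly chosen point of $Y$. Let the columns of $Q_s$ be an orthonormal basis for the span of the real and imaginary parts of $u_s$ at these points.
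3. Put $v_s=Q_s^{\mathsf T}u_s$ and $\rho_s=(I-Q_sQ_s^{\mathsf T})u_s$. Let $M_s$ and $R_s$ be the Gram matrices of $v_s$ and $\rho_s$ on $Y$.
4. Draw $k$ independent features $\zeta_{s,i}(y)=\sqrt2\cos(\omega\cdot y+\beta)\,1\{|\omega|\le\Omega\}$, where $\omega\sim N(0,2(1-s\tau)I_d)$ and $\beta$ is uniform on $[0,2\pi]$.

The output is the implicitly represented matrix
$$\widetilde K=M_q+\sum_{s=1}^qR_s\circ\Big(\frac1k\sum_{i=1}^k\zeta_{s,i}\zeta_{s,i}^{\mathsf T}\Big).\tag{4}$$

The construction builds up the Gaussian kernel in $q$ small steps. The part that leaves the retained subspace at step $s$ has low rank, and it is also small near the data. For that part, about $\sqrt N$ Fourier features can stand in for all the remaining steps.

**Proposition 3.2.** *The matrix (4) can be built, and applied to any vector, in time $N^\theta\mathrm{poly}(d,r,\Lambda,1/\varepsilon)$. Except with probability $\mathrm{poly}(n,d,r,\Lambda,1/\varepsilon)e^{-\Lambda}$, for all $a\in\mathbb R^Y$,*
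$$\big|\widetilde K[a]-K_1[a]\big|\le C\varepsilon\,(K_1[a]+K_T[a])+C\lambda\|a\|^2 .$$

### 3.3 Approximation guarantees

Lemma 2.2 lets us remove the dependence on the radius. Write $T_1=1+1/(4d)$ and $T_2=T+1/(4d)$.

**Proposition 3.3.** *For any set $Y\subset\mathbb R^d$ of $N\le n$ points, a symmetric matrix $\widetilde K$ can be built and applied in time $N^\theta\mathrm{poly}(d,\Lambda,1/\varepsilon)$ such that, except with probability $\mathrm{poly}(n,d,\Lambda,1/\varepsilon)e^{-\Lambda}$, for all $a\in\mathbb R^Y$,*
$$\big|\widetilde K[a]-K_1[a]\big|\le C\varepsilon\,(K_{T_1}[a]+K_{T_2}[a])+C(\lambda/\varepsilon)\|a\|^2 .$$

Summing over scales gives our first main result.

**Theorem 3.4.** *Let $Y\subseteq X$ have $N$ points and let $\varepsilon\in(0,1)$. A randomized algorithm constructs a symmetric operator $\widetilde G$ on $V_Y$ such that, with probability at least $1-n^{-3}$,*
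$$(1-\varepsilon)G_Y\preceq\widetilde G\preceq(1+\varepsilon)G_Y .$$
*The construction, and each application of $\widetilde G$, take time $N^\theta\,\mathrm{poly}(d,\log(n\Phi),1/\varepsilon)$.*

There is no additive error, so every eigenvalue is preserved to relative accuracy $\varepsilon$.

### 3.4 Solving linear systems with a tree

Fast products do not yet give a fast solver, because $G$ can be badly conditioned. In this subsection we fix $Y\subseteq X$ with $N\ge2$ points and write $G$ and $V$ for $G_Y$ and $V_Y$.

Call a graph on $Y$ *$\Gamma$-linking*, for $\Gamma\ge1$, if any two points $x,y$ are joined by a path whose edges all have length at most $\Gamma|x-y|$. Run Kruskal's algorithm on such a graph. Each merge $e$ joins two clusters $A_e$ and $B_e$, with $|A_e|\le|B_e|$, by an edge of length $\ell_e$. Each singleton represents itself, and the merged cluster inherits the representative of $B_e$. If $x_e$ and $x_e'$ represent $A_e$ and $B_e$, put
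$$b_e=\delta_{x_e}-\delta_{x_e'},\qquad\bar\ell_e=\min(\ell_e,\kappa^{-1/2}),\qquad L=\sum_e\frac{|A_e|}{\bar\ell_e^{\,\alpha}}\,b_eb_e^{\mathsf T},$$
where $\kappa^{-1/2}=\infty$ if $\kappa=0$. Thus $L$ is the Laplacian of a weighted tree and can be applied in time $O(N)$.

**Lemma 3.5.** *On $V$ we have $G^{-1}\preceq C\Gamma^2\log^2(n\Gamma)\,L$ and $L\preceq Cn^4G^{-1}$.*

The second bound improves greatly for data that are constant on a small random set.

**Lemma 3.6.** *Given the tree and an integer $g\ge2$, one can sample in time $N\,\mathrm{poly}(\log n)$ a set $S\subseteq Y$ such that, with probability at least $1-n^{-3}$, $|S|\le CN\log^2n/g$ and*
$$L[f]\le Cg^{1+\alpha}G^{-1}[f]\qquad\text{for all }f\in V\text{ orthogonal to }V_S .$$

A system on $Y$ therefore reduces to about $g^{(1+\alpha)/2}$ systems on a set about $g$ times smaller. Since $(1+\alpha)/2<\theta$, the cost of the recursion is dominated by its top level. This gives our second main result.

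**Theorem 3.7.** *Let $Y\subseteq X$ have $N$ points and let $\varepsilon\in(0,1)$. A randomized algorithm constructs a symmetric operator $Z$ on $V_Y$ such that, with probability at least $1-1/n$,*
$$(1-\varepsilon)G_Y^{-1}\preceq Z\preceq(1+\varepsilon)G_Y^{-1}.$$
*The construction, and each application of $Z$, take time $N^\theta\,\mathrm{poly}(d,\log(n\Phi),1/\varepsilon)$. In particular, for every $f\in V_Y$, the vectors $a=G_Y^{-1}f$ and $\widehat a=Zf$ satisfy $G[\widehat a-a]\le\varepsilon^2G[a]$.*

With $Y=X$, the running time is $n^{1.626+o(1)}$ whenever $d$, $\log\Phi$ and $1/\varepsilon$ are $n^{o(1)}$. It remains truly subquadratic when they are at most a small fixed power of $n$.

## 4 Application to Energy Balancing Weights

Energy balancing reweights a subsample so as to minimize its energy distance to the full sample (Huling and Mak, 2024). The minimum can be much smaller than a typical distance, so relative accuracy matters. Our results give it when the weights are not restricted in sign. The energy distance is the case $\alpha=1$, $\kappa=0$.

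**Corollary 4.1.** *Let $Y$ be a nonempty proper subset of $X$ and let $u$ be the uniform distribution on $X$. In time $n^\theta\mathrm{poly}(d,\log(n\Phi),1/\varepsilon)$, and with probability at least $1-2/n$, one can find real weights $a$ on $Y$ with sum one for which $G[a-u]$ is within a factor $1+\varepsilon$ of its minimum over all such weights.*

## 5 Discussion

We have shown that Euclidean distance matrices can be approximated spectrally, and inverted approximately, in truly subquadratic time on arbitrary high-dimensional data. The argument uses the presence of all fine scales in (1) twice. Those scales absorb the sampling error in Theorem 3.4, and they give the comparison with a tree in Lemma 3.5.

The results have several limitations. The running time is polynomial in $1/\varepsilon$. A logarithmic dependence seems unlikely, given the conditional lower bounds for high-accuracy kernel products of Alman et al. (2020). We have not optimized the polynomial factors or studied rounding errors, and we make no claim about practical speed. The tree uses only first differences, which restricts the solver to $\alpha<2$. Smoother Matérn covariances and nonnegativity constraints on the weights are not covered.

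## Appendix: Standard tools

**(T1) Gaussian tails.** If $\xi\sim N(0,I_d)$, then $\mathbb P(|\xi|^2>2d+3\Lambda)\le e^{-\Lambda}$ (Laurent and Massart, 2000). Hence $\mathbb P(|\xi|>\Omega/\sqrt2)\le e^{-\Lambda}$.

**(T2) Matrix Chernoff bound.** Let $W_i$ be independent random $m\times m$ matrices with $0\preceq W_i\preceq U$, where $U$ is fixed and positive definite, and let $W=\sum_iW_i$. For $\delta\in(0,1)$ and any $\Lambda>0$, except with probability $2me^{-\Lambda}$,
$$|W[a]-\mathbb EW[a]|\le\delta\,\mathbb EW[a]+(3\Lambda/\delta)\,U[a]\qquad\text{for all }a .$$
This is the bound of Tropp (2012) applied to $W+3\Lambda\delta^{-2}U$, normalized by its mean, with the deterministic term split into pieces that are at most $U$. Taking $\delta=1/2$ gives $\mathbb EW\preceq2W+12\Lambda U$.

**(T3) Preconditioned Chebyshev iteration.** Suppose $A$ and $P$ are positive definite and $\mu_1A^{-1}\preceq P\preceq\mu_2A^{-1}$, with $\mu_1,\mu_2>0$ known. Then $O(\sqrt{\mu_2/\mu_1}\log(2/\eta))$ applications of $A$ and $P$ implement a symmetric linear operator between $(1-\eta)A^{-1}$ and $(1+\eta)A^{-1}$ (Spielman and Teng, 2014).

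We also use the Schur product theorem, that $M\circ M'\succeq0$ whenever $M,M'\succeq0$.

## Technical Proofs

**Proof of Lemma 2.1.** On the support of $a$, write $K_{t/2}$ as the Gram matrix of unit vectors $m_x\in\mathbb R^m$. The matrix $\sum_xa_xm_xm_x^{\mathsf T}$ has trace $\sum_xa_x$ and squared Frobenius norm $K_t[a]$. Apply the Cauchy–Schwarz inequality to its eigenvalues. ∎

**Proof of Lemma 2.2.** Put $v=1/(4t)$, $v'=1/(4t')$ and $\vartheta=v/(v+h^2)$. Since $K_t(x,y)=(\pi/t)^{d/2}\int p_v(z-x)p_v(z-y)\,dz$, we have
$$K_t^\psi[a]=(\pi/t)^{d/2}\int\|\Psi(z)\|^2dz,\qquad\Psi(z)=\sum_ya_y\psi(y)p_v(z-y).$$
Likewise $K_{t'}[a]=(\pi/t')^{d/2}\int A^2$, where $A=\sum_ya_yp_{v'}(\cdot-y)$. Completing the square gives
$$p_v(z-y)\,p_{h^2}(z'-y)=p_{v+h^2}(z'-z)\,p_{v'}\big(z+\vartheta(z'-z)-y\big).$$
Multiply by $a_y\varphi(z')$, sum over $y$, and integrate over $z'$. The result is
$$\Psi(z)=\mathbb E\big[\varphi(z+\xi)A(z+\vartheta\xi)\big],\qquad\xi\sim N(0,(v+h^2)I_d).$$
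Thus $\|\Psi(z)\|^2\le\mathbb EA(z+\vartheta\xi)^2$, and integration over $z$ proves (2).

The same identity with $\varphi\equiv1$ shows that $\Psi_0(z):=\sum_ya_yp_v(z-y)$ equals $\mathbb EA(z+\vartheta\xi)$. By the Cauchy–Schwarz inequality,
$$\|\Psi(z)-\varphi(z)\Psi_0(z)\|^2\le\delta^2\,\mathbb EA(z+\vartheta\xi)^2 .$$
Integrating, and using $\|\varphi\|\equiv1$ and the triangle inequality in $L^2$, gives (3). ∎

**Proof of Lemma 2.3.** For $t\ge\log(2n)$, the off-diagonal entries in each row of $K_t$ sum to at most $1/2$, so $K_t\succeq I/2$. Integrating over these $t$ and using $\kappa\le1$ proves the first claim.

Fix $a\in V$ and let $I(s)=t\,w(t)K_t[a]$ with $t=e^s$, so that $G[a]=\int I(s)\,ds$. By (2), $e^{(d+\alpha)s/2}I(s)$ is nondecreasing. Comparing $I$ at each grid point with its values on the two adjacent intervals gives, for every $s_0$,
$$e^{-\varepsilon/16}G[a]\le\eta\sum_{j\in\mathbb Z}I(s_0+j\eta)\le e^{\varepsilon/16}G[a].$$
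Since $w_jK_{\rho t_j}[a]\le\rho^{\alpha/2}\eta\,I(\log\rho+j\eta)$, the choice $s_0=\log\rho$ proves the last inequality of the lemma.

Now take $s_0=0$. We have $K_t[a]\le n\|a\|^2$, and also $K_t[a]\le t\Phi^2n\|a\|^2$ because $a$ sums to zero. The terms with $t_j\notin[1/B,B]$ therefore contribute at most
$$Cn\big(B^{-\alpha/2}+\Phi^2B^{\alpha/2-1}\big)\|a\|^2 .$$
By the first claim, this is at most $\varepsilon G[a]/2$ for a suitable $B$. Finally, a geometric sum gives $\sum_jw_j\le CB^{\alpha/2}$. ∎

**Proof of Lemma 3.1.** Write $h=h_0$, $R=h\Omega$ and $r=dR$. Let $\xi$ be standard normal in $\mathbb R^d$, and let $b$ be the volume of a real ball of radius $r$.

*Deconvolution.* Define $F_0(x)=\mathbb EF(x+ih\xi)$ for real $x$. The choice of $h$ gives $\mathbb E\exp(2\Omega h|\xi|+4h^2|\xi|^2)\le C$. Hence $F_0$ is real, continuous, and bounded by $C$. The mean value property in each complex coordinate gives $F_0*p_{h^2}=F$ on $\mathbb R^d$.

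Let $y\in Y$. Since $2r+2R\le1/(4d\Omega)$ and $|F|^2$ is subharmonic, every complex $z$ with $|z-y|\le2r+2R$ satisfies
$$|F(z)|^2\le(1-1/(4d))^{-2d}\mathcal M_y(F)\le2\mathcal M_y(F).$$
Split the expectation defining $F_0$ according to whether $|\xi|\le\Omega$. By (T1) and the Cauchy–Schwarz inequality,
$$\sup_{|x-y|\le2r+R}F_0(x)^2\le C\big(\mathcal M_y(F)+e^{-\Lambda}\big).\tag{5}$$

*Windows.* For $z\in\mathbb R^d$, let $m_z=\max_{|x-z|\le r}|F_0(x)|$ and
$$\varphi_z(x)=\frac{F_0(x)\,1\{|x-z|\le r\}}{m_z\sqrt b},\qquad\psi_z=\varphi_z*p_{h^2},$$
with $\varphi_z=0$ if $m_z=0$. Then $\int\varphi_z(x)^2dz\le1$ and $F(y)=b^{-1/2}\int m_z\psi_z(y)\,dz$. Apply (2) in the Hilbert space $L^2(dz)$ with $t=d/h^2$, for which $t'=T$. This gives
$$\int K_t[\psi_za]\,dz\le2K_T[a].\tag{6}$$

Let $Y_z=\{y\in Y:|y-z|\le r+R\}$, and let $a^z$ be the restriction of $\psi_za$ to $Y_z$. If $y\notin Y_z$, then
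$$|\psi_z(y)|\le b^{-1/2}\,\mathbb P\big(|y+h\xi-z|\le r,\ |\xi|>\Omega\big).$$
Integrating over these $z$ and using (T1),
$$\int_{\{z:\,y\notin Y_z\}}|\psi_z(y)|\,dz\le\sqrt b\,e^{-\Lambda},\qquad\int_{\{z:\,y\notin Y_z\}}\psi_z(y)^2dz\le e^{-\Lambda}.$$
The first estimate gives
$$\Big|\sum_ya_yF(y)-b^{-1/2}\int m_z\sum_ya^z_y\,dz\Big|\le Ce^{-\Lambda}\|a\|_1 .\tag{7}$$
For any vector $c$ we have $K_t[c]\le\|c\|_1^2$. So the second estimate, Minkowski's inequality and (6) give
$$\int K_t[a^z]\,dz\le4K_T[a]+2e^{-\Lambda}\|a\|_1^2 .$$

*Conclusion.* By Lemma 2.1, $|\sum_ya_y^z|\le(|Y_z|\,K_t[a^z])^{1/2}$. The square of the integral term in (7) is therefore at most
$$\Big(b^{-1}\int m_z^2|Y_z|\,dz\Big)\int K_t[a^z]\,dz .$$
The first factor equals $\sum_yb^{-1}\int_{|z-y|\le r+R}m_z^2\,dz$. Since $(1+R/r)^d\le e$, inequality (5) bounds it by $C(1+\sum_y\mathcal M_y(F))$. It remains to note that $e^{-\Lambda}\|a\|_1^2\le\lambda\|a\|^2$. ∎

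**Proof of Proposition 3.2.** *The deterministic part.* The Gram matrix of $\chi$ on $Y$ is
$$H(x,y)=e^{-\tau|x|^2-\tau|y|^2}(1+2\tau\,x\cdot y).$$
Expanding $e^{2\tau x\cdot y}$ shows that $0\preceq H\preceq K_\tau$. By construction $M_{s-1}\circ H=M_s+R_s$, where $M_0$ is the all-ones matrix. Define
$$K^*=M_q+\sum_sR_s\circ K_{1-s\tau}.$$
Two telescoping sums give
$$K_1-K^*=\sum_sM_{s-1}\circ(K_\tau-H)\circ K_{1-s\tau},\qquad H^{\circ q}=M_q+\sum_sR_s\circ H^{\circ(q-s)} .$$
Hence $H^{\circ q}\preceq K^*\preceq K_1$. Moreover,
$$(K_1-H^{\circ q})(x,y)=e^{-|x|^2-|y|^2}\sum_{j\ge0}(1-\pi_j)\frac{(2x\cdot y)^j}{j!},\qquad\pi_j=\prod_{i<j}(1-i/q)_+ .$$
Each term is positive semidefinite, and $1-\pi_j\le j^2/q$. The terms with $j\le J$ thus sum to at most $\varepsilon K_1$. The remaining terms have diagonal at most $\mathbb P(\mathrm{Poisson}(2r^2)>J)\le e^{-\Lambda}$, so they sum to at most $\lambda I$. We conclude that
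$$0\preceq K_1-K^*\preceq\varepsilon K_1+\lambda I.\tag{8}$$

*The residuals are small near the data.* For complex $z$ we have $|\chi(z)|^2\le e^{4\tau|\mathrm{Im}\,z|^2}$, and hence $|u_s(z)|\le e^{2|\mathrm{Im}\,z|^2}$. Condition on the steps before $s$. Apply (T2), with $\delta=1/2$ and $U=3I$, to the matrices $\mathrm{Re}\,(u_s(z)u_s(z)^*)$ at the $k$ sampled points. Their sum vanishes on the orthogonal complement of the columns of $Q_s$. So, outside an event of probability $4k(d+1)e^{-\Lambda}$, every real unit vector $c$ satisfies
$$\sum_{y\in Y}\mathcal M_y(c\cdot\rho_s)\le C\Lambda N/k .\tag{9}$$
Condition on all the $Q_s$, and assume (9) for every $s$.

*The Fourier features.* For a feature $\zeta=\zeta_{s,i}$,
$$(R_s\circ\zeta\zeta^{\mathsf T})[a]=\sup_{|c|=1}\Big(\sum_ya_y\,\zeta(y)\,c\cdot\rho_s(y)\Big)^2 .$$
Since $|\zeta(z)|\le\sqrt2\,e^{\Omega|\mathrm{Im}\,z|}$, the function $F=\zeta\,(c\cdot\rho_s)/\sqrt2$ satisfies the hypotheses of Lemma 3.1, and $\mathcal M_y(F)\le e^2\mathcal M_y(c\cdot\rho_s)$. By (9), each of the independent terms in (4) satisfies
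$$k^{-1}R_s\circ\zeta\zeta^{\mathsf T}\preceq U:=C\big(1/k+\Lambda N/k^2\big)(K_T+\lambda I).$$
Our choice of $k$ ensures that $(3\Lambda/\varepsilon)U\preceq\varepsilon(K_T+\lambda I)$.

Without the truncation of $\omega$, the mean of $\zeta\zeta^{\mathsf T}$ would be $K_{1-s\tau}$. By (T1), the truncation subtracts a positive semidefinite matrix with diagonal at most $e^{-\Lambda}$. Also $\sum_sR_s(y,y)\le1$, because $K^*\preceq K_1$. Therefore $0\preceq K^*-\mathbb E\widetilde K\preceq\lambda I$. Applying (T2) with $\delta=\varepsilon$ and using (8) proves the error bound.

*Running time.* Each $v_s$ has at most $2k$ coordinates, and $u_s$ and $\rho_s$ have at most $2k(d+1)$. Evaluating the $u_s$ at the sampled points and orthonormalizing take $O(q^2k^3d)$ operations by classical algorithms, which is $N^{3/2}$ times a polynomial factor. Evaluating $v_s$ and $\rho_s$ on $Y$ takes two matrix products for each $s$.

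Let $\mathbf R$ and $\mathbf Z$ have rows $\rho_s(y)$ and $(\zeta_{s,i}(y))_i$. The entry at $y$ of $(R_s\circ\mathbf Z\mathbf Z^{\mathsf T})a$ is the inner product of row $y$ of $\mathbf Z$ with row $y$ of $\mathbf R(\mathbf R^{\mathsf T}\mathrm{diag}(a)\mathbf Z)$. All the products involved have one dimension equal to $N$ and two dimensions at most $\sqrt N\,\mathrm{poly}(d,\Lambda,1/\varepsilon)$. Splitting them into blocks gives the stated time. ∎

**Proof of Proposition 3.3.** Put $h=\sqrt d$, $D=\lceil4d/\varepsilon^2\rceil$ and $\Delta=8d^{3/2}\Omega/\varepsilon^2$. Take a cubical grid of side $\Delta$ with a uniformly random offset, together with its translates by $(j\Delta/D)(1,\dots,1)$ for $1\le j<D$. For each cube $c$ of these $D$ grids, let $\varphi_c=D^{-1/2}1_c$ and $\psi_c=\varphi_c*p_{h^2}$. Each $\psi_c$ is a product of differences of normal distribution functions.

The vector $\varphi=(\varphi_c)_c$ has norm one everywhere. Coordinate $i$ separates $z$ from $z'$ in at most $D|z_i-z_i'|/\Delta+1$ of the grids, so
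$$\|\varphi(z)-\varphi(z')\|^2\le2\big(\|z-z'\|_1/\Delta+d/D\big).$$
Thus (3) applies with $t=1$ and $\delta=\varepsilon$.

Let $Y_c$ consist of the points of $Y$ within $\ell_\infty$-distance $h\Omega$ of $c$. Then
$$\mathbb E\sum_c|Y_c|=ND(1+2h\Omega/\Delta)^d\le eND .$$
The sum can be computed coordinate by coordinate, and we redraw the offset until it is at most $6ND$. Each attempt succeeds with probability at least $1/2$, and we allow $O(\Lambda)$ attempts. Every $Y_c$ lies in a ball of radius $\mathrm{poly}(d,\Lambda,1/\varepsilon)$.

Let $\widetilde K_c$ be given by Proposition 3.2 for each nonempty $Y_c$, after translation. Let $a^c$ be the restriction of $\psi_ca$ to $Y_c$, and define
$$\widetilde K[a]=\sum_c\widetilde K_c[a^c].$$
The time bound follows from $\sum_c|Y_c|^\theta\le6DN^\theta$.

By (T1), $\sum_{c:\,y\notin Y_c}\psi_c(y)^2\le e^{-\Lambda}$ for each $y$. Minkowski's inequality then gives, for every $t$,
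$$\Big|\Big(\sum_cK_t[a^c]\Big)^{1/2}-K_t^\psi[a]^{1/2}\Big|\le\sqrt\lambda\,\|a\|.\tag{10}$$
Combining (10) with (2) gives $\sum_cK_t[a^c]\le4K_{t+1/(4d)}[a]+2\lambda\|a\|^2$ for $t\in\{1,T\}$. Also $\sum_c\|a^c\|^2\le\|a\|^2$. Summing the bounds of Proposition 3.2 therefore yields
$$\Big|\widetilde K[a]-\sum_cK_1[a^c]\Big|\le C\varepsilon\,(K_{T_1}[a]+K_{T_2}[a])+C\lambda\|a\|^2 .$$
Finally, (10), (3) and $K_1\preceq2K_{T_1}$ yield
$$\Big|\sum_cK_1[a^c]-K_1[a]\Big|\le C\varepsilon K_{T_1}[a]+C(\lambda/\varepsilon)\|a\|^2 .$$
Adding these two inequalities completes the proof. ∎

**Proof of Theorem 3.4.** Apply Lemma 2.3 with accuracy $\varepsilon/2$. It gives $\mathrm{poly}(d,\log(n\Phi),1/\varepsilon)$ scales. For each scale, apply Proposition 3.3 to the points $\sqrt{t_j}\,Y$ with accuracy $\varepsilon'=\varepsilon/(C_1T)$, obtaining $\widetilde K_j$. Let $\widetilde G$ be the restriction of the form $\sum_jw_j\widetilde K_j$ to $V_Y$. By Lemma 2.3, for $a\in V_Y$,
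$$\Big|\widetilde G[a]-\sum_jw_jK_{t_j}[a]\Big|\le C\Big(\varepsilon'T+\frac{\lambda B\log n}{\varepsilon'}\Big)G[a].$$
The first term in parentheses contributes at most $\varepsilon G[a]/4$ if $C_1$ is large. Take $\Lambda=C_2\log(nd\Phi/\varepsilon)$ with $C_2$ large. Because $T$ is polynomial in $d$ and $\Lambda$, the second term also contributes at most $\varepsilon G[a]/4$, and the total failure probability is at most $n^{-3}$. ∎

**Proof of Lemma 3.5.** We first record four properties of the merges.

(a) The distance from $A_e$ to $Y\setminus A_e$ is at least $\ell_e/\Gamma$, because every graph edge leaving $A_e$ has length at least $\ell_e$.

(b) The set $A_e\cup B_e$ is connected by edges of length at most $\ell_e$. In particular $|x_e-x_e'|\le n\ell_e$.

(c) Two different sets $A_e$ are disjoint or nested, and in the nested case their sizes differ by a factor of at least two. Hence $\sum_e|A_e|\le N\log_2N$.

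(d) For $a\in V$ we have $a=\sum_ea(A_e)b_e$, where $a(A)=\sum_{x\in A}a_x$. To see this, move the total mass of $A_e$ from $x_e$ to $x'_e$ at each merge.

By (d), the $b_e$ form a basis of $V$, and
$$L^{-1}[a]=\sum_e\bar\ell_e^{\,\alpha}\,a(A_e)^2/|A_e| .$$
Next, $\gamma(r)\le C\min(r,\kappa^{-1/2})^\alpha$, so (b) gives $G[b_e]\le C(n\bar\ell_e)^\alpha$. Since $b_eb_e^{\mathsf T}\preceq G[b_e]\,G^{-1}$, property (c) proves the second inequality of the lemma.

For the first inequality, fix integers $i$ and $j$. Let $\mathcal A$ be the family of sets $A_e$ with $2^i\le|A_e|<2^{i+1}$ and $2^j\le\bar\ell_e<2^{j+1}$. Suppose it is nonempty, so that $2^j\le\kappa^{-1/2}$. By (c), its members are disjoint. Together with the rest of $Y$ they form a partition, and by (a) different parts are at distance at least $\sigma=2^j/\Gamma$.

Let $\Lambda_1=C_1\log(n\Gamma)$ with $C_1$ large, put $s_j=\Lambda_1/\sigma^2$, and take $t\in[s_j,2s_j]$. Write $K_t=K^{\rm in}+K^{\rm out}$, where $K^{\rm in}$ keeps the entries within parts. By Lemma 2.1,
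$$K^{\rm in}[a]\ge\sum_{A\in\mathcal A}a(A)^2/|A| .$$

With $m_e=\min(1,\bar\ell_e/2^j)$, we claim that for all merges $e,e'$,
$$|b_e^{\mathsf T}K^{\rm out}b_{e'}|\le C(n\Gamma)^2e^{-\Lambda_1/8}\,m_em_{e'} .\tag{11}$$
Call $e$ *short* if $n\ell_e\le\sigma/4$. The endpoints of a short $e$ lie in the same part, at distance at most $n\Gamma m_e\sigma$ from each other. If $e$ is not short, then $1\le4n\Gamma m_e$. On $\{|z|\ge\sigma/2\}$, the function $e^{-t|z|^2}$ and its directional derivatives of order $l\le2$ are at most $C\sigma^{-l}e^{-\Lambda_1/8}$.

Now apply the mean value theorem along each short merge in the pair $e,e'$, and the triangle inequality to each merge that is not short. Terms within one part vanish. For terms in different parts, the segments involved stay at distance at least $\sigma/2$. This proves (11).

By (d), (11) and the Cauchy–Schwarz inequality,
$$\sum_{A\in\mathcal A}\frac{a(A)^2}{|A|}\le K_t[a]+Cn^3\Gamma^2e^{-\Lambda_1/8}\sum_ea(A_e)^2m_e^2 .\tag{12}$$
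Since $s_j\ge\kappa$, we have $2^{j\alpha}\le C(\Lambda_1\Gamma^2)^{\alpha/2}\int_{s_j}^{2s_j}w$. The intervals $[s_j,2s_j]$ are disjoint. Because $0<\alpha<2$,
$$\sum_{j\in\mathbb Z}2^{j\alpha}\min(1,\bar\ell_e/2^j)^2\le C\bar\ell_e^{\,\alpha}.$$
Average (12) over $t\in[s_j,2s_j]$ with weight $w$, multiply by $2^{(j+1)\alpha}$, and sum over $j$ and the $O(\log n)$ values of $i$. Using $|A_e|\le n$, we obtain
$$L^{-1}[a]\le C(\log n)(\Lambda_1\Gamma^2)^{\alpha/2}\,G[a]+C(\log n)\,n^4\Gamma^2e^{-\Lambda_1/8}\,L^{-1}[a].$$
For large $C_1$, the last coefficient is at most $1/2$. Thus $L^{-1}\preceq C\Gamma^2\log^2(n\Gamma)\,G$, and inversion proves the first inequality. ∎

**Proof of Lemma 3.6.** Let $\Lambda_0=C_0\log n$ with $C_0$ large. Form $S_0$ by keeping each point independently with probability $\min(1,\Lambda_0/g)$. Independently choose each merge $e$ with probability $p_e=\min(1,\Lambda_0|A_e|/g)$. Let $S$ consist of $S_0$ and the points $x_e,x_e'$ of the chosen merges.

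By (c), $\mathbb E|S|\le CN\log^2n/g$. We repeat the sampling, at most $O(\log n)$ times, until $|S|$ is at most twice this bound. This conditioning at most doubles the failure probabilities below.

If $N>g$, then except with probability $ne^{-\Lambda_0}$ the set $S_0$ meets the $g$ nearest neighbors of every point, where a point counts as its own neighbor. Assume this, and condition on $S_0$. We define a vector $b'_e$ for each merge.

- If $|A_e\cup B_e|\le g$, then $|x_e-x_e'|\le g\ell_e$ by (b), and we put $b_e'=b_e$.
- Otherwise, (b) shows that each of $x_e$ and $x'_e$ has at least $g$ points within distance $g\ell_e$. So there are $s,s'\in S_0$ within that distance of $x_e,x_e'$ respectively, and we put $b_e'=(\delta_{x_e}-\delta_s)-(\delta_{x_e'}-\delta_{s'})$.

In both cases $b_e-b_e'\in V_{S_0}$ and $G[b'_e]\le C(g\bar\ell_e)^\alpha$. These vectors are used only in the analysis.

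For each $e$ with $p_e<1$, put
$$W_e=\frac{1\{e\text{ chosen}\}}{p_e}\,\frac{|A_e|}{\bar\ell_e^{\,\alpha}}\,b_e'b_e'^{\mathsf T}\preceq\frac{Cg^{1+\alpha}}{\Lambda_0}\,G^{-1}.$$
By (T2), except with probability $2ne^{-\Lambda_0}$,
$$\sum_e\mathbb EW_e\preceq2\sum_eW_e+Cg^{1+\alpha}G^{-1}.$$
Let $f$ be orthogonal to $V_S$. Then $b_e'\cdot f=b_e\cdot f$ for every $e$. This number is zero for every chosen $e$, including every $e$ with $p_e=1$. Hence $\sum_eW_e[f]=0$ and $\sum_e\mathbb EW_e[f]=L[f]$, which proves the lemma. ∎

**Proof of Theorem 3.7.** *A linking graph.* We use the shifted grids of Chan (1998). For each power of two $\sigma\in[2,2\Phi]$, take the grid of side $(d+1)\sigma$ and its translates by $j\sigma(1,\dots,1)$ for $1\le j\le d$. Join the points in each occupied cube by a star.

Given $x\ne y$, choose $\sigma$ with $|x-y|<\sigma\le2|x-y|$. Each coordinate separates $x$ from $y$ in at most one of the $d+1$ grids, so some cube contains both points. The graph is therefore $\Gamma$-linking with $\Gamma=2(d+1)\sqrt d$. The graph and the tree can be built in time $N\,\mathrm{poly}(d,\log(n\Phi))$.

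*The recursion.* For each set $Y$ in the recursion, we construct an operator $Z_Y$ with
$$\tfrac14G_Y^{-1}\preceq Z_Y\preceq4G_Y^{-1}.\tag{13}$$
Let $g$ be a parameter chosen below. If $N\le g$, invert $G_Y$ directly. Otherwise construct $\widetilde G$ by Theorem 3.4 with accuracy $1/2$, the tree Laplacian $L$, the set $S$ of Lemma 3.6, and recursively $Z_S$.

Let $E_0$ be the inverse of the restriction of the form $\widetilde G$ to $V_S$, extended by zero on the orthogonal complement. By (13) for $S$ and (T3), $O(\log n)$ applications of $\widetilde G$ and $Z_S$ implement a symmetric operator $E$, also zero on that complement, with
$$(1-n^{-2})E_0\preceq E\preceq(1+n^{-2})E_0 .$$
Define
$$P=E+(I-E\widetilde G)\,L\,(I-\widetilde GE).$$
For $f\in V_Y$, put $f_0=f-\widetilde GE_0f$ and $f_1=f-\widetilde GEf$. Then $f_0$ is orthogonal to $V_S$, and
$$\widetilde G^{-1}[f]=E_0[f]+\widetilde G^{-1}[f_0],\qquad\widetilde G^{-1}[f_1-f_0]\le n^{-4}E_0[f],\qquad P[f]=E[f]+L[f_1].$$
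Lemma 3.6 and the second inequality of Lemma 3.5 give
$$L[f_1]\le2L[f_0]+2L[f_1-f_0]\le Cg^{1+\alpha}\widetilde G^{-1}[f_0]+CE_0[f].$$
Thus $P\preceq Cg^{1+\alpha}\widetilde G^{-1}$. In the other direction, the first inequality of Lemma 3.5 gives
$$\widetilde G^{-1}[f]\le2E_0[f]+2\widetilde G^{-1}[f_1]\le C\Gamma^2\log^2(n\Gamma)\,P[f].$$
By (T3), $O(\Gamma\log(n\Gamma)\,g^{(1+\alpha)/2})$ applications of $\widetilde G$ and $P$ implement an operator between $\frac12\widetilde G^{-1}$ and $\frac32\widetilde G^{-1}$. This operator satisfies (13), and we take it as $Z_Y$.

*Running time.* Let $\mathcal T(Y)$ be the cost of applying $Z_Y$. Since $\alpha<2$,
$$\mathcal T(Y)\le Q_1g^{3/2}\big(Q_2N^\theta+\mathcal T(S)\big),$$
where $Q_1=C\Gamma\log^2(n\Gamma)$ and $Q_2=\mathrm{poly}(d,\log(n\Phi))$. Because $\theta>3/2$, we can choose $g=\mathrm{poly}(d,\log n)$ so that the bound of Lemma 3.6 guarantees
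$$Q_1g^{3/2}\,(|S|/N)^\theta\le1/2 .$$
Induction then gives $\mathcal T(Y)\le N^\theta\mathrm{poly}(d,\log(n\Phi))$. The sizes of the sets decrease geometrically, so the total construction time obeys the same bound. There are at most $\log_2n$ levels, and each fails with probability at most $2n^{-3}$.

*Final accuracy.* Construct a new $\widetilde G$ for the original set $Y$, with accuracy $\varepsilon/4$. Apply (T3) to it, with preconditioner $Z_Y$ and $\eta=\varepsilon/4$. The resulting operator $Z$ lies between $(1-\varepsilon)G_Y^{-1}$ and $(1+\varepsilon)G_Y^{-1}$. The total failure probability is at most $(2\log_2n+1)n^{-3}\le1/n$. The last assertion follows from $\|G_Y^{1/2}ZG_Y^{1/2}-I\|\le\varepsilon$. ∎

**Proof of Corollary 4.1.** Fix $y\in Y$ and put $a_0=\delta_y-u$. We must minimize $G[a_0+b]$ over $b\in V_Y$. We have $G[a_0]\le C\Phi^2$. Every $a_0+b$ has an entry equal to $-1/n$, so by Lemma 2.3 the minimum is at least $1/(Cn^2\log n)$.

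Construct $\widetilde G$ on all of $X$ with accuracy $\varepsilon/8$. The minimizer $b^*$ of $\widetilde G[a_0+b]$ solves a linear system in the restriction of $\widetilde G$ to $V_Y$. Precondition this system by the operator of Theorem 3.7 for $Y$ with accuracy $1/2$, and apply (T3) with accuracy $\eta$. The output $\widehat b$ satisfies
$$\widetilde G[a_0+\widehat b]-\widetilde G[a_0+b^*]=\widetilde G[\widehat b-b^*]\le\eta^2\,\widetilde G[b^*]\le\eta^2\,\widetilde G[a_0].$$
For $\eta=\varepsilon/(Cn^2\Phi)$, this is at most $\varepsilon/8$ times the minimum of $G[a_0+b]$, and only $O(\log(n\Phi/\varepsilon))$ iterations are needed. The weights $a=\delta_y+\widehat b$ therefore have the required property. ∎

## References

Ahle, T. D., M. Kapralov, J. B. T. Knudsen, R. Pagh, A. Velingker, D. P. Woodruff, and A. Zandieh (2020). Oblivious sketching of high-degree polynomial kernels. *SODA*.

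Alman, J., T. Chu, A. Schild, and Z. Song (2020). Algorithms and hardness for linear algebra on geometric graphs. *FOCS*.

Backurs, A., P. Indyk, C. Musco, and T. Wagner (2021). Faster kernel matrix algebra via density estimation. *ICML*.

Ball, K. (1992). Eigenvalues of Euclidean distance matrices. *Journal of Approximation Theory 68*.

Chan, T. M. (1998). Approximate nearest neighbor queries revisited. *Discrete & Computational Geometry 20*.

Dereziński, M., D. LeJeune, D. Needell, and E. Rebrova (2024). Fine-grained analysis and faster algorithms for iteratively solving linear systems. arXiv:2405.05818.

Faul, A. C., G. Goodsell, and M. J. D. Powell (2005). A Krylov subspace algorithm for multiquadric interpolation in many dimensions. *IMA Journal of Numerical Analysis 25*.

Geoga, C. J. and M. O'Neil (2026). Linear-cost polyharmonic spline interpolation of arbitrary degree. arXiv:2608.11462.

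Gumerov, N. A. and R. Duraiswami (2007). Fast radial basis function interpolation via preconditioned Krylov iteration. *SIAM Journal on Scientific Computing 29*.

Huling, J. D. and S. Mak (2024). Energy balancing of covariate distributions. *Journal of Causal Inference 12*.

Indyk, P., M. Kapralov, K. Sheth, and T. Wagner (2025). Improved algorithms for kernel matrix-vector multiplication under sparsity assumptions. *ICLR*.

Indyk, P. and S. Silwal (2022). Faster linear algebra for distance matrices. *NeurIPS*.

Laurent, B. and P. Massart (2000). Adaptive estimation of a quadratic functional by model selection. *Annals of Statistics 28*.

Le Gall, F. and F. Urrutia (2018). Improved rectangular matrix multiplication using powers of the Coppersmith–Winograd tensor. *SODA*.

Mandel, J. (1993). Balancing domain decomposition. *Communications in Numerical Methods in Engineering 9*.

Musco, C. and C. Musco (2017). Recursive sampling for the Nyström method. *NeurIPS*.

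OpenAI (2026). An upper bound of 9/4 for the matrix multiplication exponent. Preprint.

Rahimi, A. and B. Recht (2007). Random features for large-scale kernel machines. *NeurIPS*.

Schäfer, F., T. J. Sullivan, and H. Owhadi (2021). Compression, inversion, and approximate PCA of dense kernel matrices at near-linear computational complexity. *Multiscale Modeling & Simulation 19*.

Schoenberg, I. J. (1938). Metric spaces and positive definite functions. *Transactions of the American Mathematical Society 44*.

Shah, R., S. Silwal, and H. Xu (2025). Even faster kernel matrix linear algebra via density estimation. arXiv:2510.02540.

Simon, B. (1983). Semiclassical analysis of low lying eigenvalues, I. *Annales de l'Institut Henri Poincaré A 38*.

Spielman, D. A. and S.-H. Teng (2014). Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. *SIAM Journal on Matrix Analysis and Applications 35*.

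Székely, G. J. and M. L. Rizzo (2013). Energy statistics: A class of statistics based on distances. *Journal of Statistical Planning and Inference 143*.

Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. *Foundations of Computational Mathematics 12*.

Valiant, G. (2015). Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem. *Journal of the ACM 62*.

Vybíral, J. (2020). A variant of Schur's product theorem and its applications. *Advances in Mathematics 368*.

Woodruff, D. P. and A. Zandieh (2020). Near input sparsity time kernel embeddings via adaptive sampling. *ICML*.
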